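\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}

\title{Nilpotent splittings of groups separated by sets of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely presented group whose Cayley graph is coarsely separated by a subset of polynomial growth of degree $d$. Under an ascending chain condition, we prove that $G$ virtually splits over a virtually nilpotent subgroup with growth of degree at most $d$. Without this condition, we obtain an action on a real tree in place of the splitting. It follows that, for every $d$, virtually splitting over a virtually abelian group of rank at most $d$ is a quasi-isometry invariant of CAT(0) groups.
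\end{abstract}

\section{Introduction}

The geometric study of splittings goes back to Stallings \cite{Sta}, who showed that splittings over finite groups can be read in the Cayley graph. Papasoglu \cite{Pap} did the same for splittings of finitely presented groups over two-ended groups. In higher rank the algebraic side is well understood: there is the algebraic torus theorem of Dunwoody and Swenson \cite{DS}, and for graphs of free abelian groups Beeker \cite{Bee} computes the JSJ decomposition over abelian groups of rank at most $d$, for every $d$. On the geometric side, Mosher, Sageev and Whyte \cite{MSW} prove quasi-isometry invariance under Poincar\'e duality assumptions on vertex groups, and Margolis \cite{Mar} under homological assumptions at infinity.

Bensaid, Genevois and Tessera \cite{BGT1} proposed to measure separating sets by their volume. They related coarse separation to splittings in hyperbolic groups \cite{BGT2} and in right-angled Artin groups \cite{BGT3,BGT4}. They ask whether a group which is coarsely separated by a family of polynomial growth must virtually split over a subgroup of polynomial growth \cite[Question 1.6]{BGT2}. This paper is about that question.

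Let $G$ be a finitely generated group and $\mathcal Z$ a family of subsets of $G$, possibly a single one. The family \emph{coarsely separates} $G$ if there is $L$ with the following property: for every $t$, the complement of the $L$-neighbourhood of some $Z\in\mathcal Z$ in the Cayley graph has two components containing points at distance at least $t$ from $Z$. For an integer $d\ge0$, we say that $G$ is \emph{$d$-separated} if this holds for a family such that $|Z\cap B(x,n)|\le Cn^d$ for all $Z\in\mathcal Z$, $x\in G$ and $n\ge1$. This property is invariant under quasi-isometry. Three examples should be kept in mind.

\begin{itemize}
\item A group which splits over an undistorted copy of $\Z^d$ is $d$-separated.
\item The product of a cocompact hyperbolic triangle group with $\Z^{d-1}$ is $d$-separated, but it splits over an abelian group only after passing to a subgroup of finite index.
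\item A horosphere is a Euclidean plane which coarsely separates $\mathbb H^3$, and closed hyperbolic $3$-manifold groups have no nilpotent splitting. So growth has to be measured with the balls of $G$.
\end{itemize}

We say that a group has \emph{degree at most $d$} if each of its finitely generated subgroups has growth $O(n^d)$ for its own word metric. By Gromov's theorem \cite{Gro}, such a group is locally virtually nilpotent. A \emph{surface group} is the fundamental group of a closed hyperbolic surface.

\begin{theorem}\label{tree}
Let $G$ be a finitely presented, $d$-separated group. Then one of the following holds.
\begin{enumerate}
\item The group $G$ is virtually nilpotent, of degree at most $d+1$.
\item There is a normal subgroup $N$ of degree at most $d$ such that $G/N$ is virtually a surface group.
\item The group $G$ acts isometrically on an $\R$-tree, without global fixed point, and with arc stabilizers of degree at most $d$.
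\end{enumerate}
\end{theorem}

To pass from an $\R$-tree to a splitting, Rips theory needs a stability hypothesis. We say that $G$ satisfies the \emph{chain condition} if it has no infinite strictly increasing sequence of finitely generated virtually nilpotent subgroups, each of finite index in the next. CAT(0) groups, mapping class groups and subgroups of $GL_n(\Z)$ satisfy this condition.

\begin{theorem}\label{main}
Let $G$ be a finitely presented, $d$-separated group satisfying the chain condition. Then one of the following holds.
\begin{enumerate}
\item The group $G$ is virtually nilpotent, of degree at most $d+1$.
\item There is a finitely generated normal subgroup $N$ of degree at most $d-1$ such that $G/N$ is virtually a surface group.
\item The group $G$ splits over a finitely generated virtually nilpotent subgroup of degree at most $d$.
\end{enumerate}
In all cases, a subgroup of finite index of $G$ has a splitting as in 3.
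\end{theorem}

This answers the question above for finitely presented groups with the chain condition, and the bound on the degree is optimal. We do not know whether the chain condition can be removed, and we do not control the distortion of the edge group.

\begin{corollary}\label{qi}
Let $G$ be a finitely presented group satisfying the chain condition. If $G$ is quasi-isometric to a group which splits over an undistorted copy of $\Z^d$, then $G$ virtually splits over a virtually nilpotent group of degree at most $d$.
\end{corollary}

\begin{corollary}\label{cat}
A CAT(0) group is $d$-separated if and only if it virtually splits over a virtually abelian group of rank at most $d$. In particular, the least rank of such a splitting is a quasi-isometry invariant of CAT(0) groups.
\end{corollary}

\begin{corollary}\label{flat}
Let $G$ be the fundamental group of a closed aspherical manifold of dimension $d+1$, and assume the chain condition. If $\R^d$ embeds quasi-isometrically in $G$, then $G$ contains $\Z^d$.
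\end{corollary}

Amenable groups are treated in section \ref{amenable}. For the other groups, we replace the separating set in section \ref{minimal} by sets of least area at larger and larger scales. Their limits in the Poisson boundary behave like the minimum cuts of a finite graph, which form a cactus by the work of Dinitz, Karzanov and Lomonosov \cite{DKL} (see \cite{EP} for ends of graphs). This gives an action on a tree or on a circle, with amenable stabilizers (sections \ref{nested} and \ref{crossing}). The growth bound is lost in the limit, and the main step is to recover it for these stabilizers. We do so in section \ref{growth}. The results above are proved in section \ref{final}.

\section{Preliminaries}

We fix a finite symmetric generating set $S$ of $G$, such that the Cayley graph becomes simply connected when its triangles are filled. We write $|x|$ for the distance from $1$ to a vertex or an edge $x$, and $B(n)=B(1,n)$. For $A\subset G$, we denote by $\partial A$ the set of edges with exactly one endpoint in $A$. Two sets $A,A'$ \emph{cross} if the four sets $A\cap A'$, $A\setminus A'$, $A'\setminus A$ and $(A\cup A')^c$ are non-empty. Otherwise they are \emph{nested}. The \emph{sides} of $A$ are $A$ and $A^c$. The \emph{cells} of a finite family of sets are the atoms of the Boolean algebra it generates. The \emph{private part} of a member of the family is the part which meets no other member. Splittings are always non-trivial.

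Suppose that $G$ is $d$-separated. Taking a component in the definition, we obtain a constant $C$ and, for every $t$, a set $A\subset G$ such that
\begin{equation}\label{sep}
\text{$A$ and $A^c$ contain balls of radius $t$, and every ball of radius $n\ge1$ meets at most $Cn^d$ edges of $\partial A$.}
\end{equation}

We use Dunwoody's structure tree in the following form \cite[Chapter II]{DD}.

\begin{lemma}\label{dunwoody}
Let $Y\subset G$ be nested with all its translates. Assume that $\partial Y$ is finite modulo the stabilizer of $Y$, and that $Y$ and $Y^c$ contain arbitrarily large balls. Then $G$ splits over the stabilizer of $Y$.
\end{lemma}

If $K$ is a finitely generated group, $K_n$ denotes its ball of radius $n$ for a fixed word metric on $K$. If $K$ is virtually nilpotent, then $|K_n|$ is comparable to $n^{d'}$ for an integer $d'$, its degree. Otherwise $|K_n|/n^D\to\infty$ for all $D$ \cite{Gro,vdDW}. The next lemma is the usual averaging argument of \cite{CSC}.

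\begin{lemma}\label{csc}
Let $K$ be virtually nilpotent of degree $d'$, and $\alpha>0$. There is $c>0$ with the following property. Let $t\ge M\ge1$, and let $Y\subset K$ be such that $K_t\cap Y$ and $K_t\setminus Y$ have at least $\alpha|K_t|$ elements. Then for some $g\in K_M$, the set $Y$ separates at least $cMt^{d'-1}$ pairs $(k,kg)$ of elements of $K_{3t}$.
\end{lemma}

\begin{proof}
By averaging, there is $h\in K_{2t}$ such that $Y$ separates $k$ from $kh$ for at least $\alpha^2|K_t|^2/|K_{2t}|$ elements $k\in K_t$. Cut a geodesic word for $h$ into at most $3t/M$ subwords of length at most $M$. One of them is the required $g$.
\end{proof}

\section{Amenable groups}\label{amenable}

An amenable group of superpolynomial growth has very well connected F\o lner sets. Optimal sets are used in a similar way by Gournay and Le Coz \cite{GLC}.

\begin{lemma}\label{smallside}
Let $K$ be finitely generated, amenable and not virtually nilpotent, and let $D\ge1$. The following holds for every large integer $t$. Let $A\subset K$ and $x,y\in K$. Assume that for all $u\ge t$, each of the balls $xK_u$ and $yK_u$ meets at most $u^D$ edges of $\partial A$. Then one of $xK_t\cap A$ and $yK_t\setminus A$ has fewer than $t^{D+1}$ elements.
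\end{lemma}

\begin{proof}
Put $\alpha=1-1/(2D+2)$. By \cite{CSC}, there is $c>0$ such that $|\partial\Psi|\ge2c|\Psi|^\alpha$ for every finite $\Psi\subset K$. Define
$$J(\Psi)=\frac{|\partial\Psi|-c|\Psi|^\alpha}{|\Psi|}\ge\frac{|\partial\Psi|}{2|\Psi|}.$$
Let $\Phi$ minimize $J$ among the non-empty subsets of a F\o lner set. We can make $|\partial\Phi|/|\Phi|$ as small as we like, so after a translation we may assume that $\Phi$ contains $xK_t\cup yK_t$. If $\Phi=\Psi\sqcup\Psi'$ with $|\Psi|\le|\Psi'|$, minimality shows that the number of edges between $\Psi$ and $\Psi'$ is
$$\tfrac12\big(|\partial\Psi|+|\partial\Psi'|-|\partial\Phi|\big)\ge\tfrac c2\big(|\Psi|^\alpha+|\Psi'|^\alpha-|\Phi|^\alpha\big)\ge c'|\Psi|^\alpha,$$
where $c'=c(2-2^\alpha)/2$.

By symmetry, assume $|A\cap\Phi|\le|\Phi|/2$. Let $v(u)$ be the cardinality of $\Psi=A\cap\Phi\cap xK_u$. An edge from $\Psi$ to $\Phi\setminus\Psi$ lies in $\partial A$ or ends in $A\cap\Phi\cap xK_{u+1}$. So if $u\ge t$ and $v(u)\ge u^{D+1}$, then
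$$v(u+1)-v(u)\ge\frac{c'u^{D+1/2}-u^D}{|K_1|}\ge(u+1)^{D+1}-u^{D+1}.$$
Since $v$ is bounded, $v(t)<t^{D+1}$.
\end{proof}

\begin{corollary}\label{amenablecase}
An amenable $d$-separated group is virtually nilpotent, of degree at most $d+1$.
\end{corollary}

\begin{proof}
Lemma \ref{smallside} with $D=d+1$, applied to the sets \eqref{sep}, shows that $G$ is virtually nilpotent. Call $d'$ its degree. There are arbitrarily large $t$ with $|B(t+1)|\le1.1\,|B(t)|$. Moving a ball of radius $t$ from $A$ to $A^c$, we find one in which $A$ has density between $0.4$ and $0.6$. Lemma \ref{csc} with $M=1$ gives $t^{d'-1}=O(t^d)$.
\end{proof}

\section{Minimal cuts}\label{minimal}

Until the end of section \ref{growth}, the group $G$ is non-amenable and $d$-separated.

Let $(X_n)$ be the simple random walk on $G$. By Kesten's theorem, its Markov operator $\mathsf P$ has norm $\rho<1$ on $\ell^2(G)$. Let $(\Omega,\nu)$ be the Poisson boundary and $\nu_x=x\nu$, so that $\nu_{xg}\le|S|^{|g|}\nu_x$. Measurable subsets of $\Omega$ are taken modulo null sets. A \emph{cut} is such a subset $U$, different from $\emptyset$ and $\Omega$. We identify it with the harmonic function $h_U(x)=\nu_x(U)$. Since $h_U(X_n)\to1_U$ almost surely, $h_U$ has infimum $0$ and supremum $1$, and $U$ is determined by
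$$U^+=\{x\in G: h_U(x)>1/2\}.$$
If $U$ and $V$ are nested, so are $U^+$ and $V^+$. Pointwise convergence $h_{U_j}\to h_U$ is equivalent to $\nu(U_j\triangle U)\to0$. Indeed, $\E|1_U-h_U(X_n)|=2\E[h_U(1-h_U)(X_n)]$ tends to $0$ with $n$, and is continuous in $h_U$ for fixed $n$. In particular, crossing is an open condition.

Put $\delta_0=1/(2|S|)$. We say that $U$ is \emph{balanced at $x$} if $\delta_0\le h_U(x)\le1-\delta_0$. If $x,y$ are adjacent and $h_U(x)\ge1/2\ge h_U(y)$, then $U$ is balanced at $x$ and at $y$.

A \emph{weight of scale $r$} is a positive function $w$ on $[0,\infty)$ such that $w(0)=1$ and $\log w$ is $1/r$-Lipschitz. The \emph{area} of $A\subset G$ is $a_w(A)=\sum_{e\in\partial A}w(|e|)$. Let $\pi_n(x)$ be the probability that the walk started at $x$ visits an endpoint of an edge of $\partial A$ at some time $\ge n$.

\begin{lemma}\label{l2}
There are $\sigma<1$ and $C$ such that, for every weight of large enough scale and every $A\subset G$,
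$$\sum_{x\in G}w(|x|)\,\pi_n(x)^2\le C\sigma^{2n}a_w(A).$$
\end{lemma}

\begin{proof}
On the weighted $\ell^2$ space, $\mathsf P$ has norm at most $\rho e^{1/2r}$. Moreover $\pi_n\le\sum_{k\ge n}\mathsf P^kb$, where $b$ is the indicator function of the set of endpoints of $\partial A$.
\end{proof}

So if $A$ has finite area, $1_A(X_n)$ is eventually constant, and defines a subset $\hat A$ of $\Omega$. The map $A\mapsto\hat A$ is equivariant and commutes with Boolean operations. Conditioning on $X_n$ gives
\begin{equation}\label{sharp}
\E_x\big[\min(h_{\hat A},1-h_{\hat A})(X_n)\big]\le\pi_n(x).
\end{equation}

We write $a_r$ for the area associated to the weight
$$w_r(t)=\Big(1+\frac{t}{(d+2)r}\Big)^{-(d+2)}\ge e^{-t/r},$$
which has scale $r$. Note that $a_r(gA)\le e^{|g|/r}a_r(A)$. For large $r$, define
$$f(r)=\inf\{a_r(A): a_r(A)<\infty\text{ and }\hat A\text{ is balanced at }1\}.$$

\begin{lemma}\label{gap}
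We have $0<f(r)=O(r^d)$. There is $\kappa$ such that, for every $\varepsilon>0$ and all large $r$, every set $A$ of finite area with $e^{-\varepsilon r}\le\nu(\hat A)\le1-e^{-\varepsilon r}$ satisfies $a_r(A)\ge e^{-\kappa\varepsilon}f(r)$.
\end{lemma}

\begin{proof}
Positivity follows from lemma \ref{l2} and \eqref{sharp}. A set $A$ as in \eqref{sep} has area $O(r^d)$, and so do its translates. The walk started at the centre of either ball reaches $\partial A$ with probability at most $\sum_{n\ge t}2Cn^d\rho^n$, which is less than $1/2$ for large $t$. So $\hat A$ is balanced somewhere, and $f(r)=O(r^d)$.

Put $\kappa=2/\log(1/\sigma)$ and $n=\lfloor\kappa\varepsilon r\rfloor$. For the last assertion we may assume $a_r(A)\le f(r)$, and then $\pi_n(1)<e^{-\varepsilon r}$ by lemma \ref{l2}. If $h_{\hat A}<1/2$ on $B(n)$, then $\nu(\hat A)=\E[h_{\hat A}(X_n)]\le\pi_n(1)$ by \eqref{sharp}, a contradiction. The same applies to $A^c$. Hence $\hat A$ is balanced at some $x\in B(n)$, and $f(r)\le a_r(x^{-1}A)\le e^{n/r}a_r(A)$.
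\end{proof}

Choose sets $Y_r$ with $\hat Y_r$ balanced at $1$ and $a_r(Y_r)/f(r)\to1$. We average their translates, as in Plante's construction of transverse measures \cite{Pla}. Let $\mathcal H$ be the space of harmonic functions $G\to[0,1]$ other than the constants $0$ and $1$. It is locally compact, and exhausted by the compact sets $\{\delta\le h(1)\le1-\delta\}$. Let $m_r\ge1$ be the sum of $e^{-|x|/\sqrt r}$ over the points $x$ at which $\hat Y_r$ is balanced. It is finite by lemma \ref{l2}. Let $\mu_r$ be the measure on $\mathcal H$ given by
$$\int\varphi\,d\mu_r=\frac1{m_r}\sum_{x\in G}e^{-|x|/\sqrt r}\varphi(x^{-1}\hat Y_r).$$

\begin{proposition}\label{measure}
Along a sequence of values of $r$ tending to infinity, $\mu_r$ converges vaguely to a non-zero $G$-invariant Radon measure $\mu$, carried by the set of cuts. The representation of $G$ on $L^2(\mu)$ is weakly contained in the regular representation.
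\end{proposition}

\begin{proof}
For the weight $e^{-t/\sqrt r}$, the set $\hat Y_r^+$ has area at most $|S|m_r$, and it defines the cut $\hat Y_r$. Put $v_n(h)=\E[\min(h,1-h)(X_n)]$. Lemma \ref{l2} and \eqref{sharp}, applied to $\hat Y_r^+$, give
$$\int v_n^2\,d\mu_r\le C|S|\sigma^{2n}.$$
For $n=0$ this bounds $\mu_r$ on compact sets, so a subsequence converges to some $\mu$. The inequality passes to $\mu$. Hence for almost every $h$ the limit of $h(X_n)$ lies in $\{0,1\}$, which means that $h$ is a cut. The compact set $\{\delta_0\le h(1)\le1-\delta_0\}$ has mass $1$ for every $\mu_r$, so $\mu\ne0$. Invariance follows from $g\mu_r\le e^{|g|/\sqrt r}\mu_r$.

For $\varphi\in C_c(\mathcal H)$, put $\varphi_r(x)=m_r^{-1/2}e^{-|x|/2\sqrt r}\varphi(x^{-1}\hat Y_r)$. The coefficients of $\varphi_r$ in the right regular representation converge to those of $\varphi$ in $L^2(\mu)$. This is the weak containment.
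\end{proof}

From now on $r$ runs through this sequence. We add to $\mu$ its image under $U\mapsto U^c$, which preserves its properties. Weak containment has the following consequence.
\begin{equation}\label{temp}
\text{A subgroup of $G$ which preserves a set of finite positive $\mu$-measure is amenable.}
\end{equation}
Let $\Sigma$ be the set of cuts in the support of $\mu$.

A cut $U$ is \emph{minimal} if there are sets $A_r$ with $\hat A_r\to U$ and $\limsup a_r(A_r)/f(r)\le1$. The set $\M$ of minimal cuts is invariant under $G$ and under complementation. By a diagonal argument, it is closed in the space of cuts.

We use three inequalities, which are checked edge by edge.
\begin{itemize}
\item[(A1)] $a_r(A\cap A')+a_r(A\cup A')\le a_r(A)+a_r(A')$.
\item[(A2)] Given three sets, the total area of their intersection and of their three private parts is at most the total area of the three sets.
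\item[(A3)] Cutting a family of disjoint sets by a set $A$ increases its total area by at most $2a_r(A)$.
\end{itemize}

\begin{lemma}\label{laws}
We have $\Sigma\subset\M$, and the following properties hold.
\begin{itemize}
\item[(M1)] If $U,V\in\M$, $U\cap V\ne\emptyset$ and $U\cup V\ne\Omega$, then $U\cap V$ and $U\cup V$ belong to $\M$.
\item[(M2)] If three minimal cuts have non-empty intersection, one of them has empty private part.
\end{itemize}
\end{lemma}

\begin{proof}
By lemma \ref{l2} for the weight $w_r$, the points with $|x|>r^{2/3}$ contribute $O(r^de^{-r^{1/6}/2})$ to $\int v_0^2\,d\mu_r$. So every $U\in\Sigma$, or its complement, is a limit of cuts $x_r^{-1}\hat Y_r$ with $|x_r|\le r^{2/3}$. Hence it is minimal.

By lemma \ref{gap}, if $\hat A_r$ converges to a cut then $\liminf a_r(A_r)/f(r)\ge1$. So (M1) follows from (A1), and a counterexample to (M2) would give $4\le3$ in (A2).
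\end{proof}

\section{Nested cuts}\label{nested}

In this section we assume that no two cuts of $\Sigma$ cross.

\begin{proposition}\label{atom}
If $\mu$ has an atom $U$, then the stabilizer of $U$ is amenable and $G$ splits over it.
\end{proposition}

\begin{proof}
Only finitely many translates of $U$ are balanced at $1$, so $\partial U^+$ is finite modulo the stabilizer. The points where $h_U$ is close to $0$ or $1$ are far from $\partial U^+$. Apply lemma \ref{dunwoody} and \eqref{temp}.
\end{proof}

\begin{proposition}\label{rtree}
If $\mu$ has no atom, $G$ acts on an $\R$-tree $T$ without global fixed point. There is an invariant conull set of \emph{generic} cuts $U\in\Sigma$, to which are equivariantly associated a point $\psi(U)$ of valence two and a component $T_U$ of $T\setminus\{\psi(U)\}$, such that:
\begin{enumerate}
\item $T_{U^c}$ is the other component, and $T_U\subset T_V$ implies $U\subset V$;
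\item the generic cuts with $\psi(U)$ interior to a given arc form a set of finite positive measure.
\end{enumerate}
In particular, every arc stabilizer is amenable and fixes a minimal cut.
\end{proposition}

\begin{proof}
Two nested cuts with $h_U(x)=h_V(x)=1/2$ are equal or complementary. So we may discard the countably many $U$ for which $h_U$ takes the value $1/2$. For $x,y\in G$, let $\Sigma(x,y)$ be the set of $U\in\Sigma$ with $x\notin U^+$ and $y\in U^+$. It is totally ordered by inclusion. It has finite measure, since each of its members is balanced at a vertex of a fixed path from $x$ to $y$. The sets $U^+$ are nested, so they split four given points into two pairs in at most one way. Hence the invariant pseudo-metric $\mu(\Sigma(x,y))$ satisfies the four point condition. Let $T$ be the $\R$-tree it spans.

For $U\in\Sigma(x,y)$, let $\psi(U)$ be the point of $[x,y]$ at distance $\mu\{V\in\Sigma(x,y):V\supset U\}$ from $x$. If also $y'\in U^+$, this set of cuts is the same for $y'$. It lies in $\Sigma(x,y)\cap\Sigma(x,y')$, whose measure is the length of $[x,y]\cap[x,y']$. So $\psi(U)$ does not depend on $y$, and symmetrically it does not depend on $x$. As there is no atom, $\psi$ sends the restriction of $\mu$ to $\Sigma(x,y)$ to the length measure of $[x,y]$.

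Call $U$ generic if $\psi(U)$ avoids the countable set of branch points and of images of elements of $G$. Then $U^+$ is the preimage in $G$ of one component $T_U$ of $T\setminus\{\psi(U)\}$. Properties 1 and 2 follow, and the last assertion follows from them and \eqref{temp}.

It remains to see that orbits are unbounded. Take $U\in\Sigma$. There are translates $aU$ and $bU^c$ of measure less than $\min(\nu(U),\nu(U^c))$. Each is strictly contained in $U$ or in $U^c$, so $gU\subsetneq U$ for some $g\in\{a,b^{-1},ba\}$. Every $V\in\Sigma$ close to $U$ satisfies $gU\subsetneq V\subsetneq g^{-1}U$, so these $V$ have positive measure. The measure of the cuts between $g^nU$ and $U$ therefore tends to infinity. For each $n$, these cuts lie in a single $\Sigma(x,y)$.
\end{proof}

\section{Crossing cuts}\label{crossing}

A family of cuts is \emph{connected} if it is connected for the crossing relation. The following lemma is classical for the minimum cuts of a graph \cite{DKL}. We check that it only uses (M1) and (M2).

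\begin{lemma}\label{cycle}
Let $\C_0\subset\M$ be a finite connected family with at least two members. Its cells have a cyclic order, unique up to reversal, such that a proper non-empty union of cells is minimal if and only if it is an interval.
\end{lemma}

\begin{proof}
Suppose that a cut $V$ crosses no member of $\C_0$. Each member has a side contained in $V$ or in $V^c$, and two crossing members cannot make opposite choices. By connectedness, one side of $V$ lies in a single cell.

Let $n$ be the number of cells. Join two cells by an edge if their union is minimal. By (M2), this graph has valence at most $2$. We show by induction on $k\le n-2$ that a minimal cut $U$ made of $k$ cells spans a connected subgraph. This is clear for $k\le2$. Otherwise $U$ is crossed by a member of $\C_0$, which divides it into minimal cuts $U_1$ and $U_2$ by (M1). Say $U_1$ has at least two cells. It is crossed by a member of $\C_0$, and we can choose a side $W$ of this member such that $W$ meets $U_2$ and $W^c$ meets $U^c$. Then $W\cap U$ is minimal, smaller than $U$, and meets $U_1$ and $U_2$. By induction these three sets are connected, and so is $U$.

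Thus both sides of two crossing members are connected. The graph is therefore connected and is not a path, so it is a cycle. Every interval is minimal by (M1).
\end{proof}

We now assume that two cuts of $\Sigma$ cross. Let $\C$ be their connected component in $\Sigma$, and $G_\C$ its stabilizer. It is open in $\Sigma$ and closed under complementation.

Take a countable dense $G_\C$-invariant subset of $\C$. It is connected, so it is an increasing union of finite connected families. Their cyclic orders are compatible by lemma \ref{cycle}. We can therefore place all their cells as arcs of the circle $\R/\Z$, with lengths given by $\nu$. Let $\Lambda$ be the closure of the set of endpoints, and call \emph{gaps} the components of its complement. Passing to limits, every arc with distinct endpoints in $\Lambda$ represents a minimal cut, and every member of $\C$ is such an arc.

By uniqueness of the cyclic orders, an element of $G_\C$ permutes the endpoints in a monotone and bi-Lipschitz way. We extend it to a homeomorphism of the circle which is affine on the gaps. The restriction of $\mu$ to $\C$ becomes a $G_\C$-invariant Radon measure on pairs of distinct points of the circle, whose support contains $\C$. The kernel $N$ of the action is amenable by \eqref{temp}. The first paragraph of the last proof gives:
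\begin{equation}\label{fill}
\text{a cut which crosses no member of $\C$ has a side contained in a gap.}
\end{equation}

\begin{proposition}\label{nogap}
If there is no gap, then $G_\C=G$, and $G/N$ is virtually free or virtually a surface group. The orientation preserving subgroup of $G/N$ is conjugate to a non-elementary Fuchsian group.
\end{proposition}

\begin{proof}
By \eqref{fill}, $\Sigma=\C$ and every arc is crossed by a member of $\C$. We first prove that the orientation preserving subgroup $\Gamma$ of $G/N$ is a convergence group, possibly non-discrete.

Take a sequence in $\Gamma$, with lifts $g_n$ to $\R$. By Helly's theorem we may assume that $g_n$ converges pointwise to a monotone map $\varphi$, and that $g_n^{-1}$ converges too. If $\varphi$ is a homeomorphism, the convergence is uniform. Otherwise, after possibly inverting the sequence and translating the target coordinate, $\varphi=0$ on a maximal open interval $(b,c)$. If $c=b+1$, the sequence converges to a constant away from one point, as required.

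Suppose $c<b+1$, so that $0<\varphi<1$ on $(c,b+1)$. We may assume that $g_n^{-1}(0)$ converges to some $z\in[b,c]$, and by symmetry that $z>b$. A member of $\C$ crosses $(b,z)$. So there are compact intervals $J\subset(b,z)$ and $J'\subset(z,b+1)$ with $\mu(J\times J')>0$. For large $n$ we have
$$g_n(J\times J')\subset[-\eta_n,0)\times(0,1-\eta],$$
with $\eta>0$ fixed and $\eta_n\to0$. To reach a contradiction it suffices to show that $[-\eta',0)\times(0,1-\eta]$ has finite measure for small $\eta'$. Since $\mu$ is Radon, only the part $[-\eta',0)\times(0,\eta']$ matters. Fix a compact interval $L\subset(c,b+1)$, and take $\eta'$ such that $\eta'<\varphi<1-\eta'$ on $L$. For large $n$, the map $g_n^{-1}$ sends a given compact subset of this part into the set of arcs which contain $J$ and miss $L$. This last set has finite measure, and we have our contradiction.

A convergence group of orientation preserving homeomorphisms of the circle is conjugate into $PSL_2(\R)$. This is due to Tukia, Gabai and Casson--Jungreis \cite{Tuk,Gab,CJ} for discrete groups, and to Hinkkanen \cite{Hin} for the others. As $\Gamma$ is not amenable, it is discrete and non-elementary, or dense.

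We exclude density by an argument of Carri\`ere and Ghys \cite{CG}. A dense subgroup contains a dense free subgroup \cite{BrG}, hence pairs of elements arbitrarily close to the identity which generate a free group of rank two. Their lifts to $G$ almost fix a given non-zero continuous function of compact support on pairs of points. This contradicts proposition \ref{measure} and the spectral gap of the free group. So $\Gamma$ is a finitely generated Fuchsian group.
\end{proof}

\begin{lemma}\label{gapstab}
The stabilizer in $G_\C$ of a gap $I$ is amenable.
\end{lemma}

\begin{proof}
Let $J$ be the open interval complementary to $\bar I$. Let $g\notin N$ preserve $I$ and the orientation, and let $(z,z')\subset J$ be a component of the set of points it moves. As $g$ is affine on gaps, $z$ and $z'$ lie in $\Lambda$ and $(z,z')$ is not a gap.

Suppose $(z,z')\ne J$. By \eqref{fill}, a member of $\C$ has endpoints $y\in(z,z')$ and $y'\in\bar J\setminus[z,z']$. Say $y'<z$. Inverting $g$ if needed, we have $g^ny\to z'$. The images under $g^n$, $n\ge0$, of a small neighbourhood of $(y',y)$ are disjoint and stay away from the diagonal. This is impossible for an invariant Radon measure.

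So, modulo $N$, the orientation preserving stabilizer of $I$ acts freely on $J$. It is abelian by H\"older's theorem.
\end{proof}

The next proposition is the only place where finite presentation is used.

\begin{proposition}\label{withgap}
If there is a gap $I$, then $G$ splits over a group which has a finite index subgroup contained in the stabilizer of $I$ in $G_\C$.
\end{proposition}

\begin{proof}
Let $\C'\neq\C$ be a translate of $\C$. By \eqref{fill}, each member of $\C'$ has a side in a gap of $\C$, and by connectedness this gap $J$ is always the same. Then no member of $\C'$ divides $J^c$. So $J\cup J'=\Omega$ for a gap $J'$ of $\C'$. In particular the translates of $I$ are nested. Moreover $h_J+h_{J'}\ge1$, and the inequality is strict unless $J'=J^c$.

Say that $x\in G$ is \emph{located} in a gap $I'$ of $\C$ if $x\in I'^+$. A triangle of the Cayley graph is \emph{special} for $\C$ if one of its vertices has no location, or if its vertices have three different locations.

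A triangle has three locations for at most one translate of $\C$, since the vertices located in gaps other than $J$ are all located in $J'$. If $x$ has no location for $\C$ or for $\C'$, then $J'=J^c$, and $J$ is the unique gap of $\C$ with $h_J(x)=1/2$. Three cuts cannot be pairwise complementary, so $x$ has no location for at most two translates. Thus a triangle is special for at most seven translates of $\C$. Equivalently, the special triangles for $\C$ are finite in number modulo $G_\C$.

The \emph{type} of an oriented edge is the pair of locations of its endpoints. Fix distinct gaps $I_1,I_2$. The members of $\C$ which contain $I_1$ and miss $I_2$ form a non-empty open subset of $\C$, so they have positive measure. They are all balanced at the origin of any edge of type $(I_1,I_2)$. The translates of $\C$ being disjoint, we have
$$\sum_{x\in G_\C\backslash G}\mu\{U\in\C\text{ balanced at }x\}\le\mu\{U\text{ balanced at }1\}<\infty.$$
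So there are finitely many edges of type $(I_1,I_2)$ modulo $G_\C$.

Orient the edges of $\partial I^+$ away from $I^+$, and call two of them adjacent if they lie in a common triangle. Let $\tau$ be a connected component. It is a track in the sense of Dunwoody \cite[Chapter VI]{DD}, and $\tau=\partial Y$ for some $Y\subset G$ by simple connectivity. Along $\tau$ the type changes only at special triangles. Hence $\tau$ meets finitely many $G_\C$-orbits of oriented edges. An element of $G_\C$ which sends an oriented edge of $\tau$ to another one preserves $I$, $\tau$ and $Y$. Therefore $\tau$ is finite modulo the group $K$ of elements of $G_\C$ preserving $I$ and $Y$, and $K$ has finite index in the stabilizer of $Y$.

The translates of $I^+$ are nested, so the translates of $\tau$ can be drawn disjointly, and the translates of $Y$ are nested. One side of $Y$ contains a component of $I^+$, and the other a component of its complement. By optional stopping, the walk started in $I^+$ stays there forever with positive probability, and then $h_I(X_n)\to1$. So each component of $I^+$ contains arbitrarily large balls. The same holds for each component of the complement, which by harmonicity contains a point where $h_I<1/2$. Lemma \ref{dunwoody} applies to $Y$.
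\end{proof}

\section{Growth of stabilizers}\label{growth}

Let $K$ be a finitely generated amenable subgroup of $G$. A minimal cut $U$ is \emph{$(\delta,M)$-coherent} for $K$ if both $\bigcap_{k\in K_M}kU$ and $\bigcap_{k\in K_M}kU^c$ have measure at least $\delta$. This section is devoted to the following result.

\begin{theorem}\label{stab}
The group $K$ is virtually nilpotent of degree at most $d$ in each of the following cases.
\begin{enumerate}
\item It fixes a minimal cut.
\item There is $\delta>0$ such that, for every $m$, one can find a minimal cut $U$ and distinct cosets $g_1K,\dots,g_mK$ for which all the cuts $g_i^{-1}U$ are $(\delta,1)$-coherent.
\end{enumerate}
\end{theorem}

We go back to the sets which approximate a minimal cut, and look at their translates by a ball of $K$ of radius comparable to $r$. They are not exactly of least area, but they still avoid two configurations, which are essentially the $3$-cycles and the combs of Bencz\'ur and Goemans \cite{BeG}. For a family $\mathcal F$ of subsets of a finite set $Z$, consider the following properties.
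\begin{itemize}
\item[(L1)] If three members, or three complements of members, have a common point, then one of the three has empty private part.
\item[(L2)] There are no members $H,T_1,T_2,T_3$ such that each of the three private parts of the family $(T_1,T_2,T_3)$ meets both $H$ and $H^c$.
\item[(L3)] Any $n\ge1$ members have at most $7n/3$ cells.
\end{itemize}
The first two force the family to be one-dimensional.

\begin{lemma}\label{linear}
Assume that $\mathcal F$ covers $Z$ and satisfies (L1) and (L2). Join two points of $Z$ by an edge if they lie in a common member. Then every sphere of this graph is covered by $98$ members.
\end{lemma}

\begin{proof}
Let $H$ be a member. Cover the neighbours of $H$ outside $H$ by a minimal family $T_1,\dots,T_m$ of members meeting $H$. Each $T_i$ has a private point outside $H$, so by (L1) no point lies in three of them. Choose $y_i\in T_i\cap H$, and draw an arrow $i\to j$ if $y_i\in T_j$ and $j\ne i$. At most one arrow leaves each index, so this graph is $3$-colourable. If $m\ge7$, three indices have the same colour, which contradicts (L2). So the $1$-neighbourhood of $H$ is covered by $7$ members, and a ball of radius $2$ by $49$ members.

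It is now enough to show that a sphere has no three points $z_1,z_2,z_3$ at mutual distances at least $3$. Otherwise, join them to the centre by geodesics. In the subgraph induced on the union of these geodesics, each $z_i$ has valence one. A minimal connected induced subgraph of it containing the $z_i$ is then a tripod, or a triangle with a non-trivial path attached at each vertex.

In the first case, the centre of the tripod has three pairwise non-adjacent neighbours, which contradicts (L1). In the second case, call $y_1,y_2,y_3$ the vertices of the triangle, and $y_i'$ the next vertex on the path attached at $y_i$. If a member $H$ contains the three $y_i$, then $H$ and members $T_i\supset\{y_i,y'_i\}$ contradict (L2). If not, there are three members each containing a different pair of the $y_i$. None contains $y'_1$, and their complements contradict (L1).
\end{proof}

Let $U$ be a minimal cut, and $A_r$ sets as in the definition of minimality. Fix $\varepsilon>0$ with $e^{(\kappa+2)\varepsilon}\le7/6$. Put $s=\lfloor\eta r\rfloor$, where $\eta>0$ depends only on $G$ and $K$, and is so small that
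$$|K_{100s}|\le e^{\varepsilon r/10}\quad\text{and}\quad|S|^{|k|}\le e^{\varepsilon r/10}\text{ for all }k\in K_{100s}.$$
In particular $K_{100s}\subset B(\varepsilon r)$. In the rest of the section, $c$ and $C$ denote positive constants depending only on $G$ and $K$, and $r$ is large with respect to all other data. With $\pi_0$ the hitting probability of $\partial A_r$, put
$$\theta(g)=\sum_{k\in K_{100s}}\pi_0(gk).$$
If $A_r$ separates the endpoints of an edge of the Cayley graph of $K$, then $\pi_0\ge c$ at these endpoints. So at most $C\theta(1)$ such edges meet $K_{100s}$.

\begin{lemma}\label{green}
If the cosets $g_1K,\dots,g_mK$ are distinct, then $\sum_i\theta(g_i)\le C\sqrt m\,r^d$.
\end{lemma}

\begin{proof}
Since $K$ is amenable, the Markov operator has norm $\rho$ on $\ell^2(G/K)$. So the walk started at $y$ lies in $\bigcup g_iK_{100s}$ at time $n$ with probability at most $\sqrt m\rho^n$. This probability vanishes if $n<|y|-r$. Its sum over $n$ is thus at most $C\sqrt m\,e^{-|y|/r}\le C\sqrt m\,w_r(|y|)$. We sum over the endpoints $y$ of $\partial A_r$, and use the symmetry of the walk.
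\end{proof}

For $p\in\Omega$, let $P(p)=\{k\in K_{100s}:kp\in\hat A_r\}$. For $k,g\in K_{50s}$, we have $kp\in g\hat A_r$ if and only if $k\in gP(p)$.

\begin{lemma}\label{sample}
Assume that $U$ is $(\delta,M)$-coherent. There are $p,q\in\Omega$ such that $P=P(p)$ and $Q=P(q)$ have the following properties.
\begin{enumerate}
\item $K_M\subset P\setminus Q$.
\item Both $P$ and $Q$ differ from $A_r\cap K_{100s}$ by at most $4\theta(1)/\delta$ elements.
\item The traces of the cuts $g\hat A_r$, $g\in K_{50s}$, on the set of points $kp$ and $kq$, $k\in K_{50s}$, satisfy (L1), (L2) and (L3).
\end{enumerate}
\end{lemma}

\begin{proof}
The translates $gA_r$, $g\in K_{50s}$, have area at most $a=e^{2\varepsilon}f(r)$. Call a Boolean combination $Y$ of them \emph{visible} if $\nu(\hat Y)\ge e^{-\varepsilon r}$. If $Y$ and $Y^c$ are visible, then $a_r(Y)\ge6a/7$ by lemma \ref{gap}. So by (A3), any $n$ translates have at most $7n/3$ visible cells.

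Introduce the $n_0=|K_{50s}|$ translates one at a time. At each step, the visible cells give rise to at most $5n_0$ invisible ones. So the invisible cells of the whole family have total measure at most $5n_0^2e^{-\varepsilon r}$.

Choose $p$ at random according to $\nu$. The point $kp$ has law $\nu_k\le e^{\varepsilon r/10}\nu$. So with probability tending to $1$, all the points $kp$, $k\in K_{50s}$, lie in visible cells of the whole family. The probability that $K_M\subset P(p)$ is at least $\delta-o(1)$. The expected size of the difference in 2 is at most $\theta(1)$, so 2 fails with probability at most $\delta/4$. We can therefore choose $p$ with these three properties, and similarly $q$.

Now a Boolean combination containing one of the points $kp$, $kq$ is visible. This gives (L3). By (A2), a counterexample to (L1) would give $4\cdot6a/7\le3a$. By (A2) and (A3), a counterexample to (L2) would give $6\cdot6a/7\le5a$. Both inequalities are false.
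\end{proof}

We apply lemma \ref{linear} to $Z=K_{3s}$ and to the sets $gP\cap Z$, $g\in K_{3s}$. As $K_M\subset P$, two points $k$ and $kg$ of $Z$ with $g\in K_M$ lie in a common member. So, if $M\ge1$, the set $Z$ is the union of at most $3s+1$ spheres centred at $1$. The same applies to the complement of $Q$, and we get
\begin{equation}\label{cover}
|K_{3s}|\le98(3s+1)\min\big(|K_{6s}\cap P|,\ |K_{6s}\setminus Q|\big).
\end{equation}

\begin{lemma}\label{nilpotent}
If some minimal cut is $(\delta,1)$-coherent with $\delta>0$, then $K$ is virtually nilpotent.
\end{lemma}

\begin{proof}
A ball $K_u$ meets at most $Ca_r(A_r)/w_r(Cu)$ edges of the boundary of $A_r\cap K$ in $K$. For $u\ge s$ this is at most $u^{d+3}$. If $K$ is not virtually nilpotent, lemma \ref{smallside} shows that $A_r$ or its complement has at most $(6s)^{d+4}$ points in $K_{6s}$. By lemmas \ref{green} and \ref{sample} and by \eqref{cover}, we get $|K_{3s}|=O(s^{d+5})$ for infinitely many $s$. This is a contradiction.
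\end{proof}

Call $d'$ the degree of $K$. We assume $d'\ge d+1$ and look for a contradiction. For $g,g'\in K_M$, define the pseudo-distance
$$\Delta(g,g')=\big|\{k\in K_{20s}: P\text{ separates }kg\text{ from }kg'\}\big|.$$

\begin{lemma}\label{area}
Assume that $U$ is $(\delta,M)$-coherent. After possibly replacing $A_r$ by its complement and exchanging $p$ and $q$, there is $g\in K_M$ with $\Delta(1,g)\ge cMs^{d'-1}$. On the other hand, $\Delta(g',g'')\le C\theta(1)/\delta$ whenever $g',g''\in K_M$ are adjacent in $K$.
\end{lemma}

\begin{proof}
The second assertion follows from lemma \ref{sample}, 2, and from our bound on the number of edges of $K$ separated by $A_r$.

The sets $P$ and $Q$ differ by $O(s^d)=o(s^{d'})$ elements. So we may assume $|P\cap K_{6s}|\le\frac23|K_{6s}|$. If $|P\cap K_{6s}|\ge|K_s|/1000$, we apply lemma \ref{csc} to $P$ with $t=6s$.

Otherwise, any $98$ members of the family $(gP\cap Z)$ cover at most $|K_s|/10$ points. In the graph of lemma \ref{linear}, let $j$ be the least radius of a ball centred at $1$ which contains half of $K_s$. Let $Y$ be the union of the ball of radius $j-1$ and of $98$ members covering the sphere of radius $j$. Its density in $K_s$ lies between $0.5$ and $0.6$. By lemma \ref{csc}, there is $g\in K_M$ such that $Y$ separates $cMs^{d'-1}$ pairs $(k,kg)$ in $Z$. Such a pair is an edge of the graph, so it does not meet the ball of radius $j-1$. It is therefore separated by one of the $98$ members, which are translates of $P$.
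\end{proof}

Taking $M=1$, we see that a $(\delta,1)$-coherent cut satisfies
\begin{equation}\label{lower}
\theta(1)\ge c\,\delta\,s^{d'-1}.
\end{equation}
By lemma \ref{green}, this leaves only the borderline case $d'=d+1$.

\begin{proof}[Proof of theorem \ref{stab}]
In case 2, apply \eqref{lower} to the sets $g_i^{-1}A_r$. We get $\theta(g_i)\ge c\delta s^d$ for every $i$, which contradicts lemma \ref{green} when $m$ is large.

In case 1, the fixed cut $U$ is $(\delta,M)$-coherent for every $M$, with $\delta=\min(\nu(U),\nu(U^c))$. We now let the constants depend on $\delta$, but not on $M$. We will use this freedom to contradict (L3).

Take $M$ large and $g$ as in lemma \ref{area}. Along a geodesic from $1$ to $g$, each step has $\Delta$-length at most $Cs^d$. So there is a point $g_1$ of this geodesic such that $g_0=1$, $g_1$ and $g_2=g$ are at mutual $\Delta$-distances at least $cMs^d$.

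Let $k\in K_s$ and $i\ne j$. If $\gamma$ is uniformly distributed in $K_{21s}$, then $\gamma P$ separates $kg_i$ from $kg_j$ with probability at least $\Delta(g_i,g_j)/|K_{21s}|\ge cM/s$. Choose $n=\lceil Cs/M\rceil$ such elements independently, with $C$ large enough. We obtain a family of $n$ translates $\gamma\hat A_r$ such that, for at least half of the $k\in K_s$, the points $kg_0p$, $kg_1p$, $kg_2p$ lie in three different cells.

We now enlarge this family $4n$ times. Suppose that the current family has at most $5n$ members. One translate separates $yp$ from $yq$ for at most $|P\triangle Q|\le Cs^d$ elements $y\in K_{2s}$. So there are at most $15nCs^d\le C's^{d+1}/M$ elements $k\in K_s$ for which the family separates one of the three pairs $(kg_ip,kg_iq)$. For large $M$ this is less than $|K_s|/2$. Hence there is $k\in K_s$ such that each of these three pairs lies in a single cell, and the three cells are different.

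Add the translate $k\hat A_r$ to the family. As $K_M\subset P\setminus Q$, it contains the points $kg_ip$ and none of the points $kg_iq$. So the number of cells increases by at least $3$. After $4n$ steps, we have at most $5n$ members and at least $12n$ cells. As $12n>35n/3$, this contradicts (L3).
\end{proof}

\section{Splittings over nilpotent groups}\label{final}

\begin{proof}[Proof of theorem \ref{tree}]
By corollary \ref{amenablecase}, we may assume that $G$ is not amenable. By theorem \ref{stab}, an amenable subgroup which fixes a minimal cut has degree at most $d$. So does any group containing it with finite index.

If $\Sigma$ is nested, we conclude by propositions \ref{atom} and \ref{rtree}. If two cuts of $\Sigma$ cross and there is a gap, we conclude by lemma \ref{gapstab} and proposition \ref{withgap}, since a gap is a minimal cut. If there is no gap, the kernel $N$ has degree at most $d$, and proposition \ref{nogap} applies. When $G/N$ is virtually free, $G$ splits over a finite extension of $N$.
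\end{proof}

We recall the main theorem of Guirardel \cite{Gui}. Let a finitely generated group act minimally and non-trivially on an $\R$-tree. Assume that arc stabilizers are finitely generated, satisfy the ascending chain condition, and are not properly contained in conjugates of themselves. Then either the group splits over a subgroup fixing an arc, or the tree is a graph of actions in which each vertex action $G_v\curvearrowright T_v$ is of one of three types:
\begin{itemize}
\item simplicial;
\item axial, that is, $T_v$ is a line;
\item of Seifert type, that is, modulo its kernel $N_v$, it is dual to an arational measured foliation on a compact $2$-orbifold.
\end{itemize}
In the last case, every arc of $T_v$ is covered by finitely many $G_v$-translates of any other arc. The simplicial tree underlying the graph of actions may be taken minimal.

\begin{proof}[Proof of theorem \ref{main}]
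Finitely generated groups of degree at most $d$ have Hirsch length at most $d$. So by the chain condition, every subgroup of $G$ of degree at most $d$ is finitely generated, and increasing sequences of such subgroups stabilize. We go through the cases of the last proof which did not already give a splitting.

If $G$ is virtually nilpotent, it is infinite, and a subgroup of finite index maps onto $\Z$. It splits over the kernel, which has degree at most $d$.

Suppose that $G/N$ is virtually a surface group, as in proposition \ref{nogap}. A simple closed geodesic gives a splitting of a finite index subgroup of $G$ over a group $N\langle t\rangle$, where $t$ acts on the circle as a hyperbolic M\"obius transformation. The arc between the fixed points of $t$ is a minimal cut fixed by $N\langle t\rangle$. So this group has degree at most $d$, and $N$ has degree at most $d-1$.

There remains the tree $T$ of proposition \ref{rtree}. Guirardel's theorem applies to its minimal subtree, and we may assume that it gives a graph of actions. Let $T_v$ be a vertex tree which is not a point.

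If $T_v$ is simplicial, the minimal subtree contains an open arc without branch points. Collapsing the complement of its orbit gives a splitting over a group containing an arc stabilizer with index at most $2$.

If $T_v$ is a line, then $G_v$ is amenable, so $G_v\neq G$. Then $G$ splits over the group of an edge adjacent to $v$. This group fixes a point of $T_v$, so a subgroup of index at most $2$ fixes the whole line.

Assume finally that $T_v$ is of Seifert type and is not a line. The orbifold is hyperbolic. As it carries an arational foliation, it contains an essential simple closed geodesic. This gives a splitting of $G_v$ in which the point stabilizers of $T_v$ are elliptic, hence a splitting of $G$. Its edge group contains $K=N_v\langle t\rangle$ with finite index, where $t$ is hyperbolic in $T_v$ by arationality. The group $K$ is finitely generated and amenable. We check that it satisfies condition 2 of theorem \ref{stab}.

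Let $\ell$ be the axis of $t$. Its stabilizer in $G_v/N_v$ is virtually cyclic, so it acts discretely on $\ell$. Let $I$ be an arc of $T_v$. The translates of a short arc $J\subset\ell$ cover $I$, while those $gJ$ for which $g\ell$ is a given line cover a part of $I$ of length $O(|J|)$. So infinitely many $G_v$-translates of $\ell$ share an arc with $I$. By induction, for every $m$ there are distinct lines $g_1\ell,\dots,g_m\ell$ with a common arc. The cosets $g_iK$ are distinct.

Take a generic cut $U$ with $\psi(U)$ in this common arc. Multiplying each $g_i$ on the right by a power of $t$, we may assume that $\psi(g_i^{-1}U)$ lies in a fixed fundamental segment of $\ell$. The points $\psi(kg_i^{-1}U)$, $k\in K_1$, then lie in a segment of $\ell$ independent of $m$ and $i$. Fix generic cuts $V$ and $V'$ whose half-trees start on $\ell$ on either side of this segment and point away from it. For each $i$, the cuts $kg_i^{-1}U$, $k\in K_1$, all contain one of $V$, $V'$ and miss the other. So $g_i^{-1}U$ is $(\delta,1)$-coherent, with $\delta=\min(\nu(V),\nu(V'))$. Hence $K$ has degree at most $d$.
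\end{proof}

\begin{proof}[Proof of the corollaries]
An edge group of a splitting coarsely separates the group. So a group which virtually splits over an undistorted virtually abelian group of rank at most $d$ is $d$-separated. This gives corollary \ref{qi}.

A CAT(0) group is finitely presented and satisfies the chain condition. Its virtually nilpotent subgroups are finitely generated, virtually abelian and undistorted \cite[Chapter II.7]{BH}. This gives corollary \ref{cat}.

In corollary \ref{flat}, the image of $\R^d$ coarsely separates $G$, by coarse Alexander duality \cite{KK}. So a subgroup of finite index splits over a torsion-free virtually nilpotent group $K$ of degree at most $d$. The vertex groups have infinite index, so their homology in degree $d+1$ vanishes. The Mayer--Vietoris sequence gives $H_d(K;\Z/2)\ne0$. Hence $K$ has Hirsch length at least $d$, and since its degree is at most $d$, it is virtually $\Z^d$.
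\end{proof}

\end{document}
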